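\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,amsthm,hyperref}
\hypersetup{hidelinks}

\newtheorem{lem}{Lemma}
\newtheorem{lemma}[lem]{Lemma}
\newtheorem{theorem}[lem]{Theorem}
\newtheorem{corollary}[lem]{Corollary}
\newtheorem{definition}[lem]{Definition}
\newtheorem{conjecture}[lem]{Conjecture}

\theoremstyle{remark}
\newtheorem{remark}{Remark}

\numberwithin{lem}{section}
\numberwithin{equation}{section}

\def\Z{{\mathbb Z}}
\def\L{{\mathcal L}}
\def\U{{\mathcal U}}
\def\fa{{\mathfrak a}}
\def\hF{{\hat F}}

\title{Stability of the Laurent phenomenon and Robbins' conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Robbins conjectured that Dodgson condensation, performed in $p$-adic
floating-point arithmetic, loses no more precision over the whole computation
than it can lose in its single worst division. We prove this conjecture, and
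show that the same holds for every sequence of mutations in every cluster
algebra of geometric type. For arbitrary Laurent phenomenon algebras we prove
a weaker bound, which is attained in a graph LP algebra on three vertices.
\end{abstract}

\maketitle

\section{Introduction}
In a cluster algebra~\cite{CA1}, and more generally in a Laurent phenomenon
(LP) algebra~\cite{LP}, each new variable is obtained by dividing an exchange
polynomial by an old variable. The Laurent phenomenon says that these
divisions leave no trace: only the initial variables survive in the
denominators.

One strengthening of this statement is positivity. It was proved for cluster
algebras in~\cite{LS,GHKK}. For the graph LP algebras of~\cite{LP2} it was
recently proved by Glew~\cite{G}, and then strengthened by Glew and
Pylyavskyy~\cite{GP}.

A second strengthening asks whether the cancellations survive when every step
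is performed with a small error. It originates in one of the earliest
instances of the Laurent phenomenon~\cite{RR}, Dodgson's method for computing
determinants. Let $D^k_{i,j}$ be the $k\times k$ minor of a square matrix on
consecutive rows and columns starting at $i$ and $j$, with $D^0_{i,j}=1$.
\emph{Condensation} computes these minors from
\begin{equation}\label{eq:dodgson}
 D^{k+1}_{i,j}=\frac{D^k_{i,j}D^k_{i+1,j+1}-D^k_{i,j+1}D^k_{i+1,j}}
                    {D^{k-1}_{i+1,j+1}}.
\end{equation}
In $p$-adic floating-point arithmetic with $N$ digits, each term of the
numerator is in effect multiplied by an unknown element of $1+p^N\Z_p$. A
division by an element of valuation $r$ can then cost $r$ digits, and one
would expect such losses to add up. Robbins conjectured that they never
do~\cite{R}.

\begin{conjecture}\label{conj:robbins}
Apply condensation with $N$ digits to a matrix over $\Z_p$. If every divisor
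used in the computation has valuation at most $r\leq N$, then the computed
determinant is correct modulo $p^{N-r}$.
\end{conjecture}

To our knowledge the best previous result is that of Buhler and
Kedlaya~\cite{BK}, who related the conjecture to the Laurent phenomenon and
proved it with $3r$ in place of $r$. They also obtained bounds with a multiple
of $r$ for recurrences governed by the Caterpillar Lemma of~\cite{FZL}, and the
bound $r$ itself in a few special cases.

We prove Conjecture~\ref{conj:robbins}, together with its analogue for all
cluster algebras of geometric type.

\begin{theorem}\label{thm:cluster}
In a cluster algebra of geometric type, give the frozen variables values in
$\Z_p$ and the initial mutable variables values in $\Z_p^\times$. Perform any
finite sequence of mutations, multiplying each monomial of each exchange
relation by an arbitrary element of $1+p^N\Z_p$, where $N\geq1$. If every
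divisor has valuation at most $r\leq N$, then every computed value is correct
modulo $p^{N-r}$.
\end{theorem}

The loss is thus independent of the rank, the exchange matrix and the number
of steps. Both results follow from Theorem~\ref{thm:main}, which holds over
any integral domain. The proof treats an error as a change in the coefficients
of the algebra, rather than in the value of a variable. Changing a coefficient
of one exchange polynomial creates poles along one cluster variable only. We
can therefore introduce the errors one at a time, mutate exactly, and remove
them again one at a time.

The bound $r$ fails for general LP algebras, and already for graph LP
algebras. We prove a bound which holds in all LP algebras and is attained in
our counterexample.

In Section~\ref{sec:upper}, we recall LP seeds and their upper bounds. In
Section~\ref{sec:toric}, we introduce a class of mutation sequences containing
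both condensation and cluster mutation. In Section~\ref{sec:deform}, we prove
the deformation lemma on which everything rests. In
Section~\ref{sec:stability}, we deduce Conjecture~\ref{conj:robbins} and
Theorem~\ref{thm:cluster}. Section~\ref{sec:LP} treats arbitrary LP algebras.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Upper bounds}\label{sec:upper}

We follow~\cite[Section~2]{LP}. Let $S$ be a unique factorisation domain and
$J$ a finite set. A \emph{seed} $t$ over $S$ consists of algebraically
independent variables $x_j$ and irreducible polynomials
$F_j\in S[x_i:i\in J]$, for $j\in J$. We require that $F_j$ does not involve
$x_j$ and is not divisible by any $x_i$. Write
$\L(t)=S[x_j^{\pm1}:j\in J]$.

Set $\hF_j=F_j/m_j$, where $m_j$ is the unique monomial in the variables other
than $x_j$ with the following property: for each $i\neq j$, the substitution
$x_i\leftarrow F_i/x$ turns $\hF_j$ into a Laurent polynomial not divisible by
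$F_i$. One may equally substitute $\hF_i/x$ here~\cite[Lemma~2.6]{LP}. Note
that $x_i$ can divide $m_j$ only if $F_i$ divides $F_j|_{x_i=0}$.

\emph{Mutation} at $k$ replaces $x_k$ by $x_k'=\hF_k/x_k$. If $F_j$ does not
involve $x_k$, then $F_j'=F_j$. Otherwise $x_j$ does not divide
$m_k$~\cite[Lemma~2.7]{LP}, and we can define
\begin{equation}\label{eq:G}
 Z_j=\hF_k|_{x_j=0},\qquad G_j=F_j|_{x_k\leftarrow Z_j/x_k'}.
\end{equation}
The polynomial $F_j'$ is obtained from $G_j$ by removing all common factors
with $Z_j$ and multiplying by a Laurent monomial. The result is a seed
$\mu_kt$, defined up to units of $S$, and mutating it at $k$ returns
$t$~\cite[Propositions~2.15 and~2.16]{LP}.

\begin{definition}
The \emph{upper bound} of $t$ is the ring
$\U(t)=\L(t)\cap\bigcap_{j\in J}\L(\mu_jt)$.
\end{definition}

The upper bound contains $S$ and every $x_j$. Write an element of $\L(t)$ as
$z=\sum_dz_dx_j^d$, with the $z_d$ free of $x_j$. Substituting
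$x_j=\hF_j/x_j'$ shows that
\begin{equation}\label{eq:criterion}
 z\in\L(\mu_jt)\quad\Longleftrightarrow\quad
 F_j^{\,d}\text{ divides }z_{-d}\text{ in }\L(t)\text{ for all }d>0.
\end{equation}

The next lemma is the LP version of~\cite[Theorem~1.5]{BFZ}; see
also~\cite[Section~5]{LP} and~\cite{DL}. We include the argument for
completeness.

\begin{lemma}\label{lem:invariance}
For every $k\in J$ we have $\U(\mu_kt)=\U(t)$.
\end{lemma}

\begin{proof}
Put $t'=\mu_kt$. By symmetry it suffices to show that each $z\in\U(t')$ lies
in $\L(\mu_jt)$ for $j\neq k$. In the ring $\L(\mu_jt)$, the element
$x_j=\hF_j/x_j'$ is a unit multiple of the prime $F_j$. Let $\nu$ be the
valuation of this prime. Since $z\in\L(t)\subseteq\L(\mu_jt)[x_j^{-1}]$, we
need only show that $\nu(z)\geq0$. As $z\in\L(\mu_jt')$, it is enough to show
that $\nu$ vanishes on the variables of $\mu_jt'$.

This is clear for $x_i$ with $i\neq j,k$. The definition of $\hF_k$ gives
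$\nu(\hF_k)=0$, so $\nu(x_k')=0$. The remaining variable is $\hF_j'/x_j$, so
we must show that $\nu(F_j')=1$. This is immediate if $F_j$ does not involve
$x_k$.

Suppose that it does. Then $F_j$ does not divide $Z_j$, which is nonzero and
free of $x_k$. Hence $\nu(F_j')=\nu(G_j)$. Let $\L_0=S[x_i^{\pm1}:i\neq j]$
and write $\hF_k=Z_j+x_jE$ with $E\in\L_0[x_j]$. Then
$Z_j/x_k'=x_k-x_jx_kE/\hF_k$. Therefore $G_j=F_j+x_jH$ for some
$H\in\L_0[x_j,\hF_k^{-1}]$, and
\[
 G_j/x_j=m_jx_j'+H.
\]
The residue field of $\nu$ is $\kappa(x_j')$, where $\kappa$ is the fraction
field of $\L_0/(F_j)$ and $x_j'$ is transcendental over $\kappa$. The residues
of $m_j$ and $H$ lie in $\kappa$, and that of $m_j$ is nonzero. Thus
$\nu(G_j/x_j)=0$, as required.
\end{proof}

From now on, $R$ denotes an integral domain with fraction field $K$.

\begin{definition}
A \emph{point} of $t$ is a ring homomorphism $\phi:\L(t)\to K$. It is
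\emph{integral} if $\phi(\U(t))\subseteq R$.
\end{definition}

\begin{lemma}\label{lem:integral}
Let $\phi$ be a point of $t$ which maps $S$ and every $x_j$ into $R$. Let $I$
be the set of $j\in J$ with $\phi(x_j)\notin R^\times$. Suppose that the
polynomials $F_j$ with $j\in I$ are pairwise coprime, involve no $x_i$ with
$i\in I$, and satisfy $\phi(F_j)\in\phi(x_j)R$. Then $\phi$ is integral.
\end{lemma}

\begin{proof}
Expand $z\in\U(t)$ in the variables indexed by $I$, and let $c$ be the
coefficient of $\prod_{j\in I}x_j^{d_j}$. By~\eqref{eq:criterion}, $c$ is
divisible by $F_j^{-d_j}$ whenever $d_j<0$, and hence by the product of these
powers. So $z$ is a polynomial over $S[x_i^{\pm1}:i\notin I]$ in the elements
$x_j$ and $F_j/x_j$ with $j\in I$. All of these are mapped into $R$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Toric sequences}\label{sec:toric}

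We now describe the computations to which the sharp bound applies. A
\emph{term} is a monomial in $x_1,\ldots,x_n$ multiplied by a nonzero element
of $S$. An \emph{exchange sum} for the index $j$ is a formal sum of at least
two terms, which do not involve $x_j$ and have no common irreducible factor.
We do not collect like terms, and we do not require the sum to be irreducible.

Fix a sequence of indices $k_1,\ldots,k_\ell\in\{1,\ldots,n\}$. The elements
of $J_s=\{k_{s+1},\ldots,k_\ell\}$ are called \emph{active} at time $s$. Thus
a variable is active precisely when it will later be used as a divisor.

\begin{definition}\label{def:toric}
A \emph{toric sequence} consists of a cluster of $n$ algebraically independent
variables at each time $0\leq s\leq\ell$, and an exchange sum $F_j$ in that
cluster for each $j\in J_s$. With $k=k_{s+1}$, the data at time $s+1$ are
related to the data at time $s$ as follows.
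\begin{enumerate}
\item The variable $x_k$ is replaced by $x_k'=F_k/x_k$.
\item If $j\in J_{s+1}$ and $F_j$ does not involve $x_k$, then $F_j$ is
      unchanged.
\item If $j\in J_{s+1}$ and $F_j$ involves $x_k$, then exactly one term
      $\sigma_j$ of $F_k$ is free of $x_j$. The new exchange sum is obtained
      by substituting $\sigma_j/x_k'$ for $x_k$ in each term of $F_j$, and
      then multiplying throughout by a ratio of two terms.
\end{enumerate}
\end{definition}

This is the LP mutation rule in the case where each $Z_j$ in~\eqref{eq:G} is a
single term. We need two families of examples.

\begin{lemma}\label{lem:cluster}
Every finite sequence of mutations in a cluster algebra of geometric type is a
toric sequence over $\Z$.
\end{lemma}

\begin{proof}
We include the frozen variables among the $x_i$; they are never active. The
exchange sums are
$F_j=\prod_ix_i^{[b_{ij}]_+}+\prod_ix_i^{[-b_{ij}]_+}$, where
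$[b]_+=\max(b,0)$. Such a sum is determined by the ratio $\prod_ix_i^{b_{ij}}$
of its two terms. If $b_{kj}>0$, then $b_{jk}<0$, so
$\sigma_j=\prod_ix_i^{[b_{ik}]_+}$. After the substitution, the exponent of
$x_k'$ in the ratio is $-b_{kj}$, and that of $x_i$ for $i\neq k$ is
$b_{ij}+[b_{ik}]_+b_{kj}$. This is the rule for matrix mutation. The case
$b_{kj}<0$ is symmetric.
\end{proof}

The second example is the familiar cluster structure of the octahedron
recurrence~\cite{FZL,S}. We check it directly to keep track of signs.

\begin{lemma}\label{lem:dodgson}
Regard the $D^0_{i,j}$ and $D^1_{i,j}$ as indeterminates. Then the computation
of $D^2,D^3,\ldots$ from~\eqref{eq:dodgson} is a toric sequence over $\Z$. The
initial exchange sum of each active $D^1_{i,j}$ is a difference of two
monomials in the $D^0$-variables.
\end{lemma}

\begin{proof}
Store $D^k_{i,j}$ at the position $(2i+k,2j+k)\in\Z^2$, and let $x_c$ be the
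variable currently stored at $c$. A step of~\eqref{eq:dodgson} replaces $x_c$
by $F_c/x_c$, where
\begin{equation}\label{eq:Fc}
 F_c=x_{c+(1,1)}\,x_{c-(1,1)}-x_{c+(1,-1)}\,x_{c-(1,-1)}.
\end{equation}
Call the four positions in~\eqref{eq:Fc} the neighbours of $c$. Let $C_k$ be
the set of positions of the $D^{k+1}_{i,j}$, which are computed in stage $k$.
The neighbours of a position in $C_{k+1}$ all lie in $C_k$, and
$C_{k+2}\subseteq C_k$. So the active positions at the start of stage $k$ are
$C_k\cup C_{k+1}$. We show that if their exchange sums are given
by~\eqref{eq:Fc}, then the same holds at the start of the next stage.

For $b\in C_k$, the sum $F_b$ involves no variable stored in $C_k$, so it is
unchanged throughout stage $k$. Let $c\in C_{k+1}$, and let $b$ be a neighbour
of $c$. Exactly one term of $F_b$ is free of $x_c$. For
$b=c\pm(1,1)$ and $b=c\pm(1,-1)$, this term is respectively
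\[
 -x_{c\pm(2,0)}\,x_{c\pm(0,2)}\qquad\text{and}\qquad
  x_{c\pm(2,0)}\,x_{c\mp(0,2)}.
\]
These terms involve no variable stored in $C_k$. Hence only the four
neighbours of $c$ affect $F_c$ during the stage. The four substitutions turn
$F_c$ into
\[
 x_{c+(2,0)}\,x_{c-(2,0)}\,x_{c+(0,2)}\,x_{c-(0,2)}
 \left(\frac1{x'_{c+(1,1)}x'_{c-(1,1)}}
      -\frac1{x'_{c+(1,-1)}x'_{c-(1,-1)}}\right).
\]
Up to a ratio of terms, this is~\eqref{eq:Fc} in the new variables.
\end{proof}

We now attach an independent coefficient to every term, in the spirit of the
principal coefficients of~\cite{CA4}. Fix a toric sequence. For each
$j\in J_0$ and each term $\tau$ of the initial sum $F_j$, introduce an
indeterminate $u_{j,\tau}$, called its \emph{multiplier}. Let $S^\sharp$ be
the Laurent polynomial ring over $S$ in the multipliers. In case~(3) of
Definition~\ref{def:toric}, if $\tau$ has degree $e$ in $x_k$ and becomes
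$\tau'$, we give $\tau'$ the multiplier
\begin{equation}\label{eq:multiplier}
 u_{j,\tau'}=u_{j,\tau}\,u_{k,\sigma_j}^{\,e}.
\end{equation}
All other multipliers are unchanged, including those of indices which are no
longer active. This change of variables is monomial and invertible. So at
every time, $S^\sharp$ is the Laurent polynomial ring in the current
multipliers.

Define new clusters $X_1,\ldots,X_n$ by setting $X_i=x_i$ at time $0$, and
\[
 F_j^\sharp=\sum_\tau u_{j,\tau}\,\tau(X_1,\ldots,X_n),\qquad
 X_k'=F_k^\sharp/X_k.
\]
Let $t_s$ consist of the variables $X_j$ and polynomials $F_j^\sharp$ at time
$s$, for $j\in J_s$. We take its coefficient ring to be
$S^\sharp[X_i:i\notin J_s]$. The inactive variables are not inverted.

\begin{lemma}\label{lem:lift}
Each $t_s$ is a seed, its exchange polynomials are pairwise coprime, and
$m_j=1$ for all $j\in J_s$. Moreover, $\U(t_{s+1})\subseteq\U(t_s)$.
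\end{lemma}

\begin{proof}
The polynomial $F_j^\sharp$ is a linear form in at least two multipliers, and
its coefficients have no common factor. It is therefore irreducible, and it
divides no nonzero polynomial which is free of these multipliers. Distinct
indices have disjoint sets of multipliers, so the first sentence follows.

Let $k=k_{s+1}$, and suppose that $F_j^\sharp$ involves $X_k$. Then
$Z_j=u_{k,\sigma_j}\sigma_j$ in~\eqref{eq:G}. By~\eqref{eq:multiplier}, $G_j$
differs from the new polynomial $F_j^\sharp$ by a ratio of terms. The same is
true of the $j$th exchange polynomial of $\mu_kt_s$. Both polynomials are
irreducible, and the first divides no term, so they agree up to a unit.

If $k\in J_{s+1}$, it follows that $t_{s+1}=\mu_kt_s$, and
Lemma~\ref{lem:invariance} applies. Otherwise $t_{s+1}$ is obtained from
$\mu_kt_s$ by moving $X_k'$ into the coefficient ring. An element of
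$\U(t_{s+1})$ then satisfies~\eqref{eq:criterion} for every $j\neq k$. It does
so for $j=k$ as well, since it contains no negative power of $X_k'$. Hence it
lies in $\U(\mu_kt_s)=\U(t_s)$.
\end{proof}

\begin{remark}\label{rem:exact}
By Lemma~\ref{lem:lift}, every $X_i$ at every time lies in $\L(t_0)$. Setting
all multipliers to $1$ sends it to the corresponding $x_i$. So each $x_i$ is a
polynomial in the initial variables and the inverses of the initial active
variables.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A deformation lemma}\label{sec:deform}

Let $t$ be any seed over $S$. Suppose that $y$ is either one of the variables
$x_j$, or a Laurent variable of the coefficient ring $S=S_0[y^{\pm1}]$. In
both cases $\L(t)=\L_0[y^{\pm1}]$, where $\L_0$ is generated by the remaining
variables, their inverses and the remaining coefficients. Define
\[
 \Pi_y=\prod_{j:\ F_j\text{ involves }y}x_j .
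\]
For $m\geq0$, let $\Delta_m$ be the $\L_0$-linear operator with
$\Delta_m(y^a)=\binom amy^a$ for all $a\in\Z$. Vandermonde's identity gives
the Leibniz rule
\begin{equation}\label{eq:leibniz}
 \Delta_m(fg)=\sum_{l=0}^m\Delta_l(f)\,\Delta_{m-l}(g).
\end{equation}
These operators need not preserve the upper bound, but their poles are easy to
locate.

\begin{lemma}\label{lem:poles}
If $z\in\U(t)$, then $\Pi_y^m\,\Delta_m(z)\in\U(t)$.
\end{lemma}

\begin{proof}
Fix $j$ and write $z=\sum_dz_dx_j^d$. If $y=x_j$, then $\Delta_m$ multiplies
each $z_d$ by an integer. If $y\neq x_j$ and $F_j$ does not involve $y$, then
$\Delta_m$ acts on each $z_d$ and commutes with multiplication by $F_j$. In
both cases~\eqref{eq:criterion} gives $\Delta_m(z)\in\L(\mu_jt)$.

Suppose that $F_j$ involves $y$. For $d>m$, write $z_{-d}=F_j^{\,d}h$ and
apply~\eqref{eq:leibniz}. In each resulting product, at least $d-m$ of the
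factors $F_j$ are untouched. So $F_j^{\,d-m}$ divides $\Delta_m(z_{-d})$, and
$x_j^m\Delta_m(z)\in\L(\mu_jt)$ by~\eqref{eq:criterion}.

Every $x_i$ lies in $\L(\mu_jt)$. Hence
$\Pi_y^m\Delta_m(z)\in\L(\mu_jt)$ in all cases.
\end{proof}

Taylor expansion is a standard tool for following $p$-adic errors~\cite{CRV}.
Combined with Lemma~\ref{lem:poles}, it gives the following.

\begin{lemma}[Deformation lemma]\label{lem:deform}
Let $\phi$ be an integral point of $t$ and $\fa$ an ideal of $R$. Let
$\xi\in\phi(\Pi_y)\,\fa$, and suppose that $1+\xi\in R^\times$. Let $\phi'$ be
the point which agrees with $\phi$ on $\L_0$ and has
$\phi'(y)=(1+\xi)\phi(y)$. Then $\phi'$ is integral, and
\[
 \phi'(z)\equiv\phi(z)\pmod\fa\qquad\text{for all }z\in\U(t).
\]
\end{lemma}

\begin{proof}
Choose $a\geq0$ such that $y^az\in\L_0[y]$. The binomial theorem gives the
finite expansion $\phi'(y^az)=\sum_m\xi^m\phi(\Delta_m(y^az))$.
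Using~\eqref{eq:leibniz} and cancelling $\phi(y)^a$, we obtain
\[
 (1+\xi)^a\phi'(z)=\phi(z)+\sum_{m\geq1}\ \sum_{l=0}^m
   \binom a{m-l}\,\xi^m\phi(\Delta_l(z)).
\]
Write $\xi=\phi(\Pi_y)\eta$ with $\eta\in\fa$. For $m\geq1$ and $l\leq m$,
Lemma~\ref{lem:poles} shows that
\[
 \xi^m\phi(\Delta_l(z))
 =\eta^m\,\phi(\Pi_y)^{m-l}\,\phi\bigl(\Pi_y^l\Delta_l(z)\bigr)\in\fa .
\]
Finally, $(1+\xi)^a$ is a unit of $R$ congruent to $1$ modulo $\fa$.
\end{proof}

\begin{remark}\label{rem:single}
In the seed $t_s$ of Section~\ref{sec:toric}, a multiplier $y=u_{j,\tau}$
occurs in at most one exchange polynomial. So $\Pi_y=X_j$ if $j$ is active,
and $\Pi_y=1$ otherwise. This is the reason that only one divisor enters the
bound.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Stability}\label{sec:stability}

Fix a toric sequence and a homomorphism $S\to R$. Give the initial variables
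values in $R$, with those of the active variables nonzero. By
Remark~\ref{rem:exact}, every variable of the sequence then has a well-defined
\emph{exact value} in $K$.

Let $I$ be the set of $j\in J_0$ for which the value of $x_j$ is not a unit.
The initial values are \emph{admissible} if, for each $j\in I$, the sum $F_j$
involves no $x_i$ with $i\in I$, and its value is divisible by the value of
$x_j$. This is automatic when all active variables have unit values.

Now choose an \emph{error} $\epsilon_{s,\tau}\in R$ for each step $s$ and each
term $\tau$ of the exchange sum used in that step. Starting from the initial
values, define the \emph{computed values} $\tilde x_i\in K$ by
\begin{equation}\label{eq:run}
 \tilde x_k'=\frac1{\tilde x_k}\sum_\tau(1+\epsilon_{s,\tau})\,
   \tau(\tilde x_1,\ldots,\tilde x_n),\qquad k=k_s .
\end{equation}
We call $d_s=\tilde x_k$ the \emph{divisor} of step $s$, and we assume that
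all divisors are nonzero. A relative error in the division itself can be
absorbed into the $\epsilon_{s,\tau}$.

\begin{theorem}[Stability]\label{thm:main}
Suppose that the initial values are admissible. Let $\fa$ be an ideal of $R$
such that, for every error $\epsilon$ and every divisor $d$,
\begin{equation}\label{eq:hypothesis}
 1+\epsilon\in R^\times\qquad\text{and}\qquad\epsilon/d\in\fa .
\end{equation}
Then all computed and exact values lie in $R$, and each computed value is
congruent to the corresponding exact value modulo $\fa$.
\end{theorem}

\begin{proof}
Let $\phi_s$ be the point of $t_s$ which extends $S\to R$, sends every
multiplier to $1$, and sends each $X_i$ at time $s$ to the computed value
$\tilde x_i$ at time $s$. It is well defined, because the computed value of an
active variable is a later divisor and so is nonzero. We prove by induction on
$s$ that
\begin{equation}\label{eq:claim}
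 \phi_s(z)\in R\quad\text{and}\quad\phi_s(z)\equiv\phi_0(z)\pmod\fa
 \qquad\text{for all }z\in\U(t_s).
\end{equation}
This makes sense since $\U(t_s)\subseteq\U(t_0)$. It implies the theorem: for
a variable $X_i$ at time $s$, the computed value is $\phi_s(X_i)$ and the
exact value is $\phi_0(X_i)$.

For $s=0$, the claim follows from admissibility and
Lemmas~\ref{lem:integral} and~\ref{lem:lift}. Suppose that it holds at time
$s$. Put $k=k_{s+1}$ and $\epsilon_\tau=\epsilon_{s+1,\tau}$.

\medskip
\noindent\emph{Step 1: introducing the errors.}
Starting from $\phi_s$, change the value of each multiplier $u_{k,\tau}$ from
$1$ to $1+\epsilon_\tau$, one multiplier at a time. By
Remark~\ref{rem:single}, the relevant product $\Pi_y$ is $X_k$, whose value is
the divisor $d_{s+1}$. So Lemma~\ref{lem:deform} applies to each change,
by~\eqref{eq:hypothesis}. We obtain an integral point $\psi$ of $t_s$ which is
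congruent to $\phi_s$ on $\U(t_s)$. By~\eqref{eq:run},
\[
 \psi(X_k')=\psi(F_k^\sharp)/\psi(X_k)=\tilde x_k'.
\]

\medskip
\noindent\emph{Step 2: changing the seed.}
If $k\notin J_{s+1}$, then $\L(t_{s+1})\subseteq\L(t_s)$. If $k\in J_{s+1}$,
then $\tilde x_k'\neq0$, so $\psi$ extends to the ring $\L(t_s)[1/X_k']$,
which contains $\L(t_{s+1})$. In both cases $\psi$ restricts to a point
$\psi'$ of $t_{s+1}$. The two points agree on
$\U(t_{s+1})\subseteq\U(t_s)$, so $\psi'$ is integral.

The points $\psi'$ and $\phi_{s+1}$ agree on $S$ and on all the variables
$X_i$ at time $s+1$. They differ only on the multipliers.
By~\eqref{eq:multiplier}, $\psi'$ sends each multiplier to a product of powers
of the units $1+\epsilon_\tau$.

\medskip
\noindent\emph{Step 3: removing the errors.}
We reset the multipliers at time $s+1$ to $1$, again one at a time. Resetting
$y=u_{j,\tau}$ multiplies its value by a unit $1+\xi$, where $\xi$ lies in the
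ideal generated by the errors. If $j$ is active, then $\Pi_y=X_j$. Its value
is the divisor $d$ of the next step at $j$, and $\xi\in d\fa$
by~\eqref{eq:hypothesis}. If $j$ is not active, then $\Pi_y=1$. In this case
$\xi\in d_1\fa\subseteq\fa$, since $d_1$ is an initial value and lies in $R$.

So Lemma~\ref{lem:deform} applies to each change. After all of them we arrive
at $\phi_{s+1}$, which is therefore integral and congruent to $\psi'$ on
$\U(t_{s+1})$. Together with Steps~1 and~2, this proves~\eqref{eq:claim} at
time $s+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cluster} and
Conjecture~\ref{conj:robbins}]
Take $R=\Z_p$ and $\fa=p^{N-r}\Z_p$. The errors lie in $p^N\Z_p$ and the
divisors have valuation at most $r$, so~\eqref{eq:hypothesis} holds.
Theorem~\ref{thm:cluster} now follows from Lemma~\ref{lem:cluster}.

For condensation we use Lemma~\ref{lem:dodgson}, giving each $D^0_{i,j}$ the
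value $1$. An active variable whose value is not a unit is a matrix entry. Its
exchange sum involves only $D^0$-variables and has the value $1-1=0$. So the
initial values are admissible. By~\eqref{eq:dodgson} applied to a generic
matrix, the exact values are the minors. Hence every computed minor, and in
particular the determinant, is correct modulo $p^{N-r}$. Rounding the entries
at the outset changes the minors only by multiples of $p^N$.
\end{proof}

The same proof works over any valuation ring. The bound cannot be improved.
For a $3\times3$ matrix with central entry $p^r$, where $r\geq1$, and all other
entries units, a single error $p^N$ in the last step changes the result by an
element of valuation exactly $N-r$.

Taking the errors to be indeterminates gives a Laurent phenomenon with errors.

\begin{corollary}\label{cor:formal}
Consider a toric sequence in which the initial variables and the errors are
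indeterminates. Let $R$ be the ring generated over $S$ by the initial
variables, the inverses of the initial active variables, and all elements
$(1+\epsilon)^{-1}$ and $\epsilon/d$. Then each difference $\tilde x_i-x_i$
lies in the ideal of $R$ generated by the elements $\epsilon/d$.
\end{corollary}

\begin{proof}
The divisors are nonzero, since they specialise to cluster variables when the
errors vanish. Each error $\epsilon=d_1(\epsilon/d_1)$ lies in $R$. Now apply
Theorem~\ref{thm:main}.
\end{proof}

\begin{remark}
For condensation we may set $D^0_{i,j}=1$ in this argument, and by
admissibility we need not invert the matrix entries. The resulting identity
can be evaluated over $\mathbb C$. Suppose that the entries of an $n\times n$
matrix have modulus at most $1$, the divisors have modulus at least $\delta$,
and the errors have modulus at most $\varepsilon\leq\min(\delta,1/2)$. Then
the error in the determinant is at most $C_n\varepsilon/\delta$, where $C_n$
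depends only on $n$.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Arbitrary LP algebras}\label{sec:LP}

In a general LP algebra, the coefficients of different exchange polynomials
cannot be varied independently. We can still apply Lemma~\ref{lem:deform} to
the new variable itself. This gives a bound of the same kind as those
of~\cite{BK}, valid in every LP algebra.

Let $R$ be a valuation ring with valuation $v$, and let $N>0$. Let
$t_0,\ldots,t_\ell$ be any sequence of seeds related by mutations, and let
$\phi_0$ be an integral point of $t_0$. For example, $\phi_0$ may send $S$
into $R$ and the initial variables to units. At a step which mutates $x_k$, we
compute
\[
 \tilde x_k'=\frac{\tilde F}{\tilde x_k\,m_k(\tilde x)},\qquad
 \text{where } v\bigl(\tilde F-F_k(\tilde x)\bigr)\geq N .
\]
Let $\tilde\Pi$ be the computed value of the product $\Pi_{x_k'}$ in the new
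seed. Let $\rho$ be the maximum of $v(\tilde F\,\tilde\Pi)$ over all steps.

\begin{theorem}\label{thm:LP}
If $\rho<N$, then each computed value differs from the exact value by an
element of valuation at least $N-\rho$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:invariance}, all the seeds have the same upper bound $\U$.
Let $\fa$ be the ideal of elements of valuation at least $N-\rho$. We show by
induction that the computed values at time $s$ define an integral point
$\phi_s$ of $t_s$, congruent to $\phi_0$ on $\U$ modulo $\fa$.

Suppose that this holds at time $s$. Then $\tilde\Pi\in R$, so
$v(\tilde F)\leq\rho<N$, and hence $v(\phi_s(F_k))=v(\tilde F)$. In particular
$\phi_s(F_k)\neq0$, and $\phi_s$ induces a point $\psi$ of $t_{s+1}$ with the
same values on $\U$. We have $\tilde x_k'=(1+\xi)\psi(x_k')$, where
$\xi=\tilde F/\phi_s(F_k)-1$ satisfies
\[
 v(\xi)\geq N-v(\tilde F)\geq(N-\rho)+v(\tilde\Pi)>0 .
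\]
Lemma~\ref{lem:deform} with $y=x_k'$ completes the induction.
\end{proof}

The following example shows that Theorem~\ref{thm:LP} is sharp, and that
Theorem~\ref{thm:cluster} does not extend to graph LP algebras. Take the graph
with edges $1\to2$, $2\to1$ and $1\to3$. In the notation of~\cite{LP2,G}, the
initial exchange polynomials are $A_1+X_2+X_3$, $A_2+X_1$ and $A_3$. Starting
from the cluster $\{X_1,Y_2,X_3\}$, four mutations give in turn
\[
 X_2=\frac{A_2+X_1}{Y_2},\quad
 Y_1=\frac{A_1+X_2+X_3}{X_1},\quad
 Y_{12}=\frac{A_1+X_3+A_2Y_1}{X_2},\quad
 Y_2=\frac{Y_{12}+1}{Y_1}.
\]
The second step is not toric, because the two terms $A_1$ and $X_3$ are both
free of $X_2$.

Work over $\Z_p$ with $X_1=Y_2=X_3=A_3=1$, $A_1=-1$ and $A_2=p-1$. The exact
values are $p$, $p$, $p-1$ and $1$. Now let $N\geq3$, and multiply the term
$X_3$ in the third step by $1+p^N$. The last two values become
$p-1+p^{N-1}$ and $1+p^{N-2}$. The divisors are $1,1,p,p$, so $r=1$, but two
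digits have been lost. The four steps have $v(\tilde F\,\tilde\Pi)=1,2,2,1$,
so the loss is exactly $\rho$.

\begin{remark}
We do not determine the smallest multiple of $r$ which suffices for a given
non-toric family, such as the graph LP algebras or the cube recurrence.
\end{remark}

\end{document}
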